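\documentclass[a4paper,10pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mI}{\mathcal I}
\newcommand{\mL}{\mathcal L}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
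\newcommand{\mX}{\mathcal X}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\pp}{\mathsf p}
\newcommand{\hh}{\mathsf h}
\newcommand{\bg}{\mathbf g}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\Large\textbf{Periodic oscillations of a self-gravitating liquid ball}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
\textbf{Abstract.}
We show that Kelvin's linear modes of a self-gravitating ball of ideal liquid continue to exact,
smooth, time-periodic solutions of the three-dimensional free boundary Euler--Poisson equations.
Solutions are obtained for every degree $n\ge3$, with amplitudes in a Cantor-like set of density one
at zero. They are standing oscillations which are neither ellipsoids nor relative equilibria.
They include axisymmetric, sectoral, tesseral and polyhedral patterns.

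The problem is quasi-linear, has small divisors, and contains no physical parameter that could be
used to avoid resonances. Its linear frequencies have unbounded multiplicity.

The linearized operator is conjugated, by the Lagrangian flow of the surface and by
pseudo-differential operators, to a time-independent one plus a smoothing remainder. An inequality
valid for all spherical harmonics and all great circles then shows that every large eigenvalue of the
reduced operator increases with the amplitude. A Nash--Moser iteration concludes the proof.
\end{quote}

\emph{2020 MSC:} 35Q35, 35B10, 35R35, 37K55, 76B15.

\section{The problem and main result}

A homogeneous, incompressible, inviscid liquid fills a bounded domain $\Omega_t\subset\R^3$. It is
surrounded by vacuum, has no surface tension, and moves under its own gravity. For irrotational
motions, in suitable units, the velocity potential $\phi$ and the domain satisfy
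\begin{equation}\label{EP}
\begin{cases}
\Delta\phi=0 & \text{in }\Omega_t,\\
\text{normal velocity of }\pa\Omega_t=\text{normal derivative of }\phi & \text{on }\pa\Omega_t,\\
\phi_t+\frac12|\nabla\phi|^2+V=-1 & \text{on }\pa\Omega_t,
\end{cases}
\qquad V(y)=-\frac3{4\pi}\int_{\Omega_t}\frac{dy'}{|y-y'|}.
\end{equation}
The unit ball at rest is a solution. We describe nearby states by two functions $\eta,\psi$ on the
unit sphere:
\[
\pa\Omega_t=\{R(t,x)x:\ x\in\Sp\},\qquad R=(1+3\eta)^{1/3},\qquad \psi(t,x)=\phi(t,R(t,x)x).
\]
Integrals over $\Sp$ and $\T=\R/2\pi\Z$ are taken with total mass one, and $\|\cdot\|_s$ is the norm
of $H^s(\T\times\Sp)$. Let $\mH_j$ be the space of real spherical harmonics of degree $j$, and
$\Pi_j$ the orthogonal projection onto it. Kelvin \cite{Kelvin} found that an infinitesimal
deformation in $\mH_j$ oscillates with frequency $\sqrt{\lm_j}$, where
\[
\lm_j=jg_j,\qquad g_j=\frac{2(j-1)}{2j+1}.
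\]
Fix $n\ge3$ and $Y\in\mH_n$ with $\int Y^2=1$, and put $g=g_n$, $\lm=\lm_n$, $\om_0=\sqrt\lm$.
The corresponding solution of the linearized equations is $(\eta,\psi)=w_0(\om_0t,x)$, with
\begin{equation}\label{w0}
w_0(t,x)=\Big(Y(x)\cos t,\ -\frac{\om_0}nY(x)\sin t\Big).
\end{equation}
Let $\Gamma$ be the group of those $O\in O(3)$ for which $Y\circ O=\varsigma(O)Y$ with
$\varsigma(O)=\pm1$. We say that $Y$ is \emph{determined by its symmetries} if every
$Z\in\mH_n$ satisfying $Z\circ O=\varsigma(O)Z$ for all $O\in\Gamma$ is a multiple of $Y$.

\begin{remark}
The zonal harmonics $P_n(\cos\theta)$ have this property. So do the harmonics
$P_n^m(\cos\theta)\cos m\varphi$ with $n/3<m\le n$, as one sees from the rotation by $\pi/m$ and the
reflection $\varphi\mapsto-\varphi$. Other examples are the tetrahedral, octahedral and icosahedral
harmonics of degrees $3$, $4$ and $6$.
\end{remark}

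\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $Y\in\mH_n$, $\int Y^2=1$, be determined by its symmetries. If $n=5$, let $Y$ be
zonal. Then there are

$(i)$ a number $\om_2\le-\om_0\,n(2n+3)/8$, given by \eqref{om2};

$(ii)$ constants $\e_*,C>0$ and a measurable set $\mG\subset(0,\e_*)$ with
\[
|\mG\cap(0,\e_0)|\ge\e_0(1-C\e_0)\qquad\text{for all }\e_0\le\e_*,
\]
such that for each $\e\in\mG$ problem \eqref{EP} has a solution $(\eta,\psi)=u_\e(\om_\e t,x)$, where
$u_\e=(\eta_\e,\psi_\e)\in C^\infty(\T\times\Sp;\R^2)$ and
\[
\|u_\e-\e w_0\|_s\le C_s\e^2\quad\text{for all }s,\qquad |\om_\e-\om_0-\om_2\e^2|\le C\e^3.
\]
The function $\eta_\e$ is even in $t$ and $\psi_\e$ is odd in $t$. For $O\in\Gamma$,
\begin{equation}\label{sym}
u_\e(t,Ox)=u_\e(t,x)\ \text{ if }\varsigma(O)=1,\qquad
u_\e(t,Ox)=u_\e(t+\pi,x)\ \text{ if }\varsigma(O)=-1.
\end{equation}
\end{theorem}

\begin{remark}
$(i)$ The liquid is at rest twice in each period, and every particle moves periodically
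(see Section \ref{sec:change}). At $t=0$ the body is not an ellipsoid, because its deformation has
degree $n\ge3$ to first order. A quarter period later it is $O(\e^2)$-close to the ball, so its shape
is not constant.

$(ii)$ Dilations of space preserve \eqref{EP}, up to the irrelevant Bernoulli constant, and leave time
unchanged. Hence the volume can be prescribed.

$(iii)$ The case $n=5$ is special because $\lm_{16}=4\lm_5$.
\end{remark}

\section{Motivations, questions and comments}

The classical theory of self-gravitating liquids provides two kinds of bounded motions that exist for
all times. The first are the figures of equilibrium, which are steady in a rotating frame. The second
are the ellipsoids of Dirichlet and Riemann, whose velocity field is linear and whose dynamics is
finite-dimensional; see \cite{Chandra,BKM}. Dirichlet's pulsating spheroids are the nonlinear
continuation of a Kelvin mode of degree $2$. No such reduction is available in higher degree.

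For general data, a priori estimates and local well-posedness are due to Lindblad and Nordgren
\cite{LN,Nordgren}. Bieri, Miao, Shahshahani and Wu \cite{BMSW} proved that, in two dimensions,
perturbations of size $\e$ of the disc live for a time of order $\e^{-2}$. They point out that
dispersion cannot be used to reach global results, since the domain is bounded. Tidal interactions
are studied in \cite{MS}, and rotating planar solutions with an external particle in \cite{AKV}. For
the related problem of a capillary drop, Baldi, Julin and La Manna \cite{BJL} constructed rigidly
rotating profiles. These works leave two questions open.
\begin{itemize}
\item Is there a periodic motion of a self-gravitating liquid that is neither a relative equilibrium
nor an ellipsoid?
\item Do the Kelvin modes of degree $n\ge3$ survive the nonlinearity?
\end{itemize}
Theorem \ref{thm:main} gives a positive answer to the first question, and to the second one for the
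patterns listed above. We know of no earlier result of this kind. The theorem makes no claim about
stability or about the excluded amplitudes.

The closest results concern gravity water waves, whose frequencies also grow like $\sqrt j$. For a
one-dimensional surface, standing waves were constructed by Plotnikov and Toland \cite{PT} and by
Iooss, Plotnikov and Toland \cite{IPT}, and quasi-periodic ones by Baldi, Berti, Haus and Montalto
\cite{BBHM}. For a two-dimensional surface, Iooss and Plotnikov \cite{IP} obtained steady waves, and
Feola, Montalto and Terracina \cite{FMT} quasi-periodic traveling waves on flat tori. Our problem
concerns standing waves on a curved two-dimensional surface. The eigenvalues come in clusters of size
$2j+1$, and there is no depth or lattice to vary.

Conjugating the linearized operator to a normal form plus a smoothing remainder, first by a
diffeomorphism and then by pseudo-differential operators, is the method of \cite{PT,IPT}; see
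\cite{Baldi} for its use in reversible fully nonlinear equations. On the sphere we remove only the
dependence on time. By reversibility the Lagrangian flow of the surface is periodic, and it eliminates
the transport term. What remains has order $1/2$ and can be averaged in time, as in
\cite{BBHM,Montalto}. The result is $\pa_t+i\Lambda$, with $\Lambda$ self-adjoint on $\Sp$.

We do not compute the spectrum of $\Lambda$. As in \cite{BBP}, we use monotonicity of eigenvalues in
the parameter. By Weinstein's averaging \cite{Weinstein}, monotonicity follows if a certain symbol has
positive mean on every great circle. Proposition \ref{prop:trans} proves this for \emph{every}
spherical harmonic of degree $n\ge3$. This inequality is the main new point, and it is what allows us
to treat all degrees and to dispense with axial symmetry. We also borrow the good unknown in the
linearization \cite{Lannes,BJL}, the selection of modes by space-time symmetries \cite{MRS}, and the
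idea of deducing higher regularity estimates from equivariance \cite{EM}.

\medskip
Section \ref{sec:setting} fixes the setting. Sections \ref{sec:formal} and \ref{sec:bif} construct
approximate solutions. In Sections \ref{sec:lin}--\ref{sec:inv} the linearized operator is computed,
reduced and inverted. Section \ref{sec:NM} proves Theorem \ref{thm:main}. Appendix \ref{app:A} deals
with resonances, Appendix \ref{app:B} with tame estimates, and Appendix \ref{app:C} with the two
explicit inequalities.

\section{Functional setting}\label{sec:setting}

From now on $\nabla,\dv,\Delta$ act on $\Sp$. In the coordinates $x\in\Sp$, $z=(r^3-1)/3$, where $r$
is the radius, Laplace's equation reads $(r^4\phi_z)_z+r^{-2}\Delta\phi=0$. On the surface $z=\eta$
put
\[
B=\phi_z,\qquad b=R^{-2}(\nabla\psi-B\nabla\eta),\qquad G(\eta)\psi=R^4B-b\cdot\nabla\eta,\qquad
v=V+1,\qquad\gamma=V_z .
\]
Then \eqref{EP} is equivalent to
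\begin{equation}\label{Ham}
\eta_t=G(\eta)\psi,\qquad
-\psi_t=\tfrac12R^4B^2+\tfrac12R^{-2}|\nabla\psi-B\nabla\eta|^2-B\,G(\eta)\psi+v(\eta).
\end{equation}
For an embedding $X:\Sp\to\R^3$, let $G_X$ be the Dirichlet--Neumann operator of the enclosed domain,
with the flux measured per unit area of $\Sp$, and let
\[
\mN_Xh(x)=3\int\frac{h(y)}{|X(x)-X(y)|}\,dy .
\]
Both operators are real and symmetric. For $X=Rx$ they are denoted by $G(\eta)$ and $\mN(\eta)$.
Differentiating the definitions and using Laplace's equation, one finds that the variation
$(\delta\eta,\delta\psi)=(h,k+Bh)$ gives
\begin{equation}\label{shape}
\delta(G(\eta)\psi)=G(\eta)k-\dv(bh),\qquad \delta v=\gamma h-\mN(\eta)h .
\end{equation}
In particular the right-hand sides of \eqref{Ham} are $\pa_\psi H$ and $\pa_\eta H$, where
$H=\frac12\int\psi G(\eta)\psi+W(\eta)$, $\pa_\eta W=v$, $W(0)=0$. We write $\nabla H$ for the $L^2$
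gradient. At the ball $\gamma=1$, and the operators
\[
G_0=G(0),\qquad \bg=I-\mN(0),\qquad \nu=(\tfrac14-\Delta)^{1/2}
\]
act on $\mH_j$ as multiplication by $j$, $g_j$ and $j+\frac12$.

Let $\mX$ be the space of smooth pairs $(\eta,\psi)$ on $\T\times\Sp$ that satisfy \eqref{sym}, with
$\eta$ even and $\psi$ odd in $t$. Denote the time mean by $\la\cdot\ra$ and the $L^2$ product by
$(\cdot,\cdot)$, and let $\mI(\eta,\psi)=(\psi,\eta_t)$. For $U=(w,\om)\in\mX\times\R$, the gradient
of the functional
\begin{equation}\label{action}
\e^{-2}\la H(\e w)\ra-\om\big(\mI(w)-\mI(w_0)\big)
\end{equation}
is
\[
\mF(U,\e)=\big(\e^{-1}\nabla H(\e w)-\om\nabla\mI(w),\ \mI(w_0)-\mI(w)\big)\in\mX\times\R .
\]
If $\mF(U,\e)=0$, then $\e w(\om t,x)$ solves \eqref{Ham}. The derivative $\mF'=\pa_U\mF$ is
symmetric, and $\mF(U_0,0)=0$ for $U_0=(w_0,\om_0)$.

\medskip
\emph{Classes of operators.} Let $\Psi^m$ be the Fr\'echet space of classical pseudo-differential
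operators of order $m$ on $\Sp$, with symbols expanded in steps of $1/2$. Our operators depend on a
small parameter
\[
\pp=(X-x,\ \tilde a-1,\ \om-\om_0)\in C^\infty(\T\times\Sp;\R^3\times\R)\times\R ,
\]
on which rotations and time translations act in the natural way. Let $\mO^m$ be the set of germs at
$\pp=0$ of holomorphic maps $\pp\mapsto A(\pp)\in C^\infty(\T;\Psi^m)$, defined for complex $\pp$ and
equivariant under $\T\times SO(3)$. Adjoints, imaginary parts and self-adjointness refer to real
$\pp$, and are extended holomorphically.

A family $T(\pp)$ of operators, with $\pp$ real, is \emph{tame of order} $m\in\frac12\Z$ if for each
$\alpha\in\frac12\Z$ there are $r,\delta>0$ such that, for $\|\pp\|_r\le\delta$ and all integers
$s\ge0$,
\begin{equation}\label{tame}
\|\nu^\alpha T\nu^{-\alpha-m}f\|_s\le C_s\big(\|f\|_s+\|\pp\|_{s+r}\|f\|_0\big).
\end{equation}
Orders add under composition. From here on $r$ denotes a loss of derivatives. It is independent of
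$s$ and is increased finitely many times.

\begin{lemma}\label{lem:calc}
$(i)$ $\mO^m\mO^{m'}\subset\mO^{m+m'}$ and $[\mO^m,\mO^{m'}]\subset\mO^{m+m'-1}$. If $E\in\mO^0$ and
$E(0)=0$, then $(I+E)^\alpha\in\mO^0$ for every real $\alpha$.

$(ii)$ $\mN_X\in\mO^{-1}$ and $G_X\in\mO^1$. The principal symbol of $G_X$ is $|dX\,\xi^\perp|$, where
$\xi^\perp$ is $\xi$ rotated by $\pi/2$.

$(iii)$ Every $A\in\mO^{m'}$, $m'\le m$, is tame of order $m$, and $(\pp,f)\mapsto A(\pp)f$ is a smooth
tame map in the sense of \cite{Hamilton}.

$(iv)$ If $S\in\mO^{1/2}$ is self-adjoint, then $e^{i\theta S}$ is tame of order $0$, uniformly for
$|\theta|\le1$.

$(v)$ Let $\Lambda\in\mO^{1/2}$ be self-adjoint and independent of $t$, with $\Lambda(0)$ positive and
elliptic. Let $D_t=-i\pa_t$. If $|\varphi(l,\mu)|\le C\mu^{2m}$ on
$\Z\times\operatorname{spec}\Lambda(\pp)$, then $\varphi(D_t,\Lambda(\pp))$ satisfies \eqref{tame},
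with $r$ independent of $\varphi$.
\end{lemma}

\begin{proof} See Appendix \ref{app:B}. \end{proof}

By the divergence theorem $\gamma=R^{-2}x\cdot\mN(\eta)(R^2x-R\nabla R)$, and
$v=\int_0^1(\gamma-\mN)(\theta\eta)\,\eta\,d\theta$. Hence $\nabla H$ is smooth tame near zero, and
$\mF$ is smooth tame in $(U,\e)$ near $(U_0,0)$.

\section{Linearization at the ball and formal Lyapunov--Schmidt reduction}\label{sec:formal}

Let $H=H_2+H_3+\dots$ be the Taylor expansion of $H$, and let $\mL_0$ be the Hessian of
$\la H_2\ra-\om_0\mI$. The \emph{block} $(l,j)$ is spanned by the functions
$f=(f_1\cos lt,f_2\sin lt)Z$ with $Z\in\mH_j$. On it $\mL_0$ acts as
\[
\begin{pmatrix}g_j&l\om_0\\ l\om_0&j\end{pmatrix}\quad\text{if }l\ge1,\qquad\quad g_j\quad\text{if }l=0.
\]
When $l,j\ge1$ and the matrix is invertible,
\begin{equation}\label{block}
(f,\mL_0^{-1}f)=\frac1{2j}\Big(f_2^2+\frac{(jf_1-l\om_0f_2)^2}{\lm_j-l^2\lm}\Big)\int Z^2 .
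\end{equation}

\begin{lemma}\label{lem:res}
There is $c>0$ such that $|\lm_j-l^2\lm|\ge c$ for all $l\ge1$, $j\ge0$, except for $(l,j)=(1,n)$ and,
when $n=5$, for $(l,j)=(2,16)$.
\end{lemma}

\begin{proof} See Appendix \ref{app:A}. \end{proof}

Since $-I\in\Gamma$, the time mean of an element of $\mX$ is even in $x$. So the block $(0,1)$, which
corresponds to translations, does not meet $\mX$. The kernel of $\mL_0$ in $\mX$ is therefore spanned
by $w_0$ and, if $n=5$, by the unit vector $w_*$ proportional to
$(\cos2t,-\frac{\om_0}8\sin2t)P_{16}$. The operator $\mF_0'=\mF'(U_0,0)$ is
\[
\mF_0'(\hat w,\hat\om)=\big(\mL_0\hat w-\hat\om\nabla\mI(w_0),\ -(\nabla\mI(w_0),\hat w)\big),
\]
and $(\nabla\mI(w_0),w_0)=2\mI(w_0)=\om_0/n\ne0$. Hence the kernel of $\mF_0'$ is trivial if $n\ne5$,
and is spanned by $U_*=(w_*,0)$ if $n=5$. Let $\Pi_*$ be the orthogonal projection onto it, and put
$w_*=0$ if $n\neq5$. By Lemma \ref{lem:res}, $\mF_0'+\Pi_*$ is a bijection of $\mX\times\R$.

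For $w\in\ker\mL_0$, the function $\nabla H_3(w)$ has no component in a singular block. Indeed, terms
quadratic in $w_0$ have $l=0,2$ and even $j\le2n$. For $n=5$, mixed terms have $l=1,3$ and $j\ge11$,
while terms quadratic in $w_*$ have $l=0,4$ and even $j$. We can thus define the quartic form
\[
\mE(w)=\la H_4(w)\ra-\tfrac12\big(\nabla H_3(w),\mL_0^{-1}\nabla H_3(w)\big),\qquad w\in\ker\mL_0 .
\]
For $n=5$, invariance under $t\mapsto t+\pi$ gives
$\mE(cw_0+yw_*)=\mE_0c^4+\mE_1c^2y^2+\mE_2y^4$.

\begin{lemma}\label{lem:five}
For $n=5$, $\kappa:=\mE_1-2\mE_0\,\mI(w_*)/\mI(w_0)\ne0$.
\end{lemma}

\begin{proof} See Appendix \ref{app:A}. \end{proof}

\begin{proposition}\label{prop:formal}
The equation $\mF=0$ has a formal power series solution with coefficients in $\mX\times\R$,
\[
w=w_0+\e w_1+\dots,\qquad \om=\om_0+\om_2\e^2+\dots,
\]
where $w_1+\mL_0^{-1}\nabla H_3(w_0)\in\R w_*$ and $\om_2/\om_0=4\mE(w_0)/g$. Its truncation
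$\bar U(\e)$ at order $K\ge3$ satisfies $\mF(\bar U(\e),\e)=O(\e^{K+1})$. If $n=5$, there is also a
polynomial $z(\e)$ with
\begin{equation}\label{zeps}
(z,U_*)=1,\qquad \mF'(\bar U(\e),\e)z=2\kappa\e^2U_*+O(\e^3).
\end{equation}
\end{proposition}

\begin{proof}
If $n\ne5$, the coefficients are found one at a time by inverting $\mF_0'$.

Let $n=5$. The same recursion solves $(I-\Pi_*)\mF=0$, $(U,U_*)=y$, by a formal series $U(y,\e)$. At
$\e=0$ it equals $(cw_0+yw_*,\om_0)$ with $c^2=1-y^2\mI(w_*)/\mI(w_0)$, and its $\e$-derivative there
is $(-\mL_0^{-1}\nabla H_3(cw_0+yw_*),0)$. The value of \eqref{action} at $U(y,\e)$ is therefore a
constant plus $\e^2\mE(cw_0+yw_*)+O(\e^3)$. Differentiation in $y$ gives
\[
\mF(U(y,\e),\e)=\e^2\big(2\kappa y+O(y^3)+O(\e)\big)U_* .
\]
Since $\kappa\ne0$, this vanishes for a formal series $y=y(\e)=O(\e)$. A truncation of
$\pa_yU(y(\e),\e)$ satisfies \eqref{zeps}.

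In both cases the equation of order $\e$ gives $w_1$ and shows that $\om$ has no linear term. The
equation of order $\e^2$, paired with $w_0$, gives
$2\om_2\mI(w_0)=4\la H_4(w_0)\ra+2(\nabla H_3(w_0),w_1)=4\mE(w_0)$.
\end{proof}

\section{Bifurcation coefficients}\label{sec:bif}

In this section $Y$ is any element of $\mH_n$ with $\int Y^2=1$. We often use the identities
$g(2n+1)=2(n-1)$, $\lm=n-1-g/2$ and
\begin{equation}\label{gradY}
|\nabla Y|^2=n(n+1)Y^2+\tfrac12\Delta Y^2 .
\end{equation}

Let $v_k,\gamma_k,\mN_k$ be the terms of degree $k$ in $\eta$. For $X=Rx$ one has
$|X(x)-X(y)|^2=R(x)R(y)|x-y|^2+(R(x)-R(y))^2$. Moreover $R^{-1/2}=1-\frac12\eta+\frac78\eta^2+\dots$,
and the kernel of $G_0$ off the diagonal is $-2|x-y|^{-3}$. Hence
\[
\mN_1=-\tfrac12(\eta\mN_0+\mN_0\eta),\qquad
\mN_2=\tfrac78(\eta^2\mN_0+\mN_0\eta^2)+\tfrac14\eta\mN_0\eta+\tfrac34[\eta,[\eta,G_0]] .
\]
The potential is homogeneous of degree $2$ under dilations, so \eqref{shape} gives
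$(\gamma-\mN)(1+3\eta)=2(v-1)$. Thus, for $k\ge1$,
\[
kv_k=(\gamma_{k-1}-\mN_{k-1})\eta,\qquad \gamma_k=\mN_k1-(3k-2)v_k .
\]
This recursion yields
\begin{equation}\label{gam}
\begin{gathered}
\gamma_1=-2\eta-\tfrac12\bg\eta,\qquad v_2=-\tfrac12\eta^2-\tfrac12\eta\,\bg\eta-\tfrac14\bg\eta^2,\\
\gamma_2=\tfrac{23}4\eta^2+\tfrac18\bg\eta^2+\tfrac74\eta\,\bg\eta+\tfrac34(G_0\eta^2-2\eta G_0\eta),
\end{gathered}
\end{equation}
and the quartic part of $W$ is $\frac1{12}\int\eta(\gamma_2-\mN_2)\eta$. By \eqref{shape},
$B=G_0\psi-\eta\Delta\psi-G_0(\eta G_0\psi)-4\eta G_0\psi+\dots$ Inserting these expansions into
\eqref{Ham} we obtain
\begin{align}
\nabla H_3&=\Big(\tfrac12|\nabla\psi|^2-\tfrac12(G_0\psi)^2+v_2,\ \ -\dv(\eta\nabla\psi)-G_0(\eta G_0\psi)\Big),
\label{H3}\\
H_4&=\frac12\int\Big(\eta^2\big(2(G_0\psi)^2-|\nabla\psi|^2+G_0\psi\,\Delta\psi\big)
+(\eta G_0\psi)\,G_0(\eta G_0\psi)\Big)\notag\\
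&\quad+\frac1{12}\int\Big(\tfrac{15}4\eta^4+\tfrac38\eta^2\bg\eta^2+\tfrac72\eta^3\bg\eta
+\tfrac94\eta^2G_0\eta^2-3\eta^3G_0\eta\Big).\label{H4}
\end{align}

Let $j$ be even, $0\le j\le2n$, and set
\[
p=\frac{gj(j+1)}n,\qquad u=2+g_j=\frac{6j}{2j+1},\qquad
\delta_j=2(j-2)-p=\frac{(2n-j)(gj-2)}n .
\]
By \eqref{gradY} and \eqref{H3}, $\Pi_j\nabla H_3(w_0)=(f_0+f_1\cos2t,\ f_2\sin2t)\,\Pi_jY^2$, where
\begin{equation}\label{f012}
f_0=-\frac{p+u}8,\qquad f_1=\frac{p-u-4g}8,\qquad f_2=\frac{\om_0j(2n-j-1)}{4n}.
\end{equation}
From \eqref{H4} and \eqref{block} we get $\mE(w_0)=-\frac1{256}\sum_j\hh_j\|\Pi_jY^2\|_0^2$, that is,
\begin{equation}\label{om2}
\frac{\om_2}{\om_0}=-\frac1{64g}\sum_{j=0,2,\dots,2n}\hh_j\,\|\Pi_jY^2\|_0^2,
\end{equation}
with
\begin{align*}
\hh_j&=8\lm(2n+3)-8p-16\lm j-3u-18j\\
&\quad+\frac{2(p+u)^2}{g_j}+\frac{4gj(2n-j-1)^2}n-\frac{j\,(p-u-4g(2n-j))^2}{4\lm-\lm_j}.
\end{align*}
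The first line comes from $H_4$. To simplify the second, use $\lm_j=j-u/2$ and
\begin{gather*}
2(p+u)^2/g_j=2p^2+24p+48-12j+2u+3\delta_j^2/(j-1),\\
p-u-4g(2n-j)=p+(4g-2)j-2(4\lm-\lm_j).
\end{gather*}
The result is
\begin{equation}\label{hj}
\begin{split}
\hh_j&=16n^2+32-8g-(16n+20+8g)j-4j^2+(8j+20)p+2p^2\\
&\quad+\frac{3\delta_j^2}{j-1}-\frac{j\,(p+(4g-2)j)^2}{4\lm-\lm_j}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:h}
For $n\ge3$ one has $\hh_0=8gn(2n+3)$, $\hh_{2n}=4g(2n-1)$, and $\hh_j\ge n(2n-j)$ for
$j=2,4,\dots,2n-2$.
\end{lemma}

\begin{proof} See Appendix \ref{app:C}. \end{proof}

Since $\Pi_0Y^2=1$, the bound on $\om_2$ in Theorem \ref{thm:main} follows.

\begin{remark}
The computation is also valid for $n=2$. With $Y=\sqrt5P_2$ it gives $\om_2/\om_0=-2.153\ldots$, in
agreement with the ordinary differential equation for Dirichlet's spheroids.
\end{remark}

\section{The linearized equation}\label{sec:lin}

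Let $U=(w,\om)\in\mX\times\R$ and $(\eta,\psi)=\e w$. Then
\begin{equation}\label{border}
\mF'(U,\e)(\hat w,\hat\om)=\big(\mL\hat w-\hat\om\nabla\mI(w),\ -(\nabla\mI(w),\hat w)\big),
\end{equation}
where $\mL$ is the linearization of $(\om\psi_t+\pa_\eta H,\ \pa_\psi H-\om\eta_t)$ at $(\eta,\psi)$.
The second right-hand side in \eqref{Ham} is stationary with respect to $B$, so $B$ need not be
varied. Using \eqref{shape}, we find
\begin{equation}\label{good}
\mL(h,k+Bh)=(L_2+BL_1,\ -L_1),\qquad
\begin{aligned}
L_1&=\om h_t+\dv(bh)-G(\eta)k,\\
L_2&=\om k_t+b\cdot\nabla k+(a-\mN(\eta))h,
\end{aligned}
\end{equation}
where
\[
a=\gamma+DB+2RB^2-R^{-1}|b|^2,\qquad D=\om\pa_t+b\cdot\nabla .
\]
These identities do not require $U$ to be a solution. If $\om\eta_t=G(\eta)\psi$, then $DR=R^2B$, and
therefore
\begin{equation}\label{aR}
aR=\gamma R+D^2\log R+(D\log R)^2-|b|^2 .
\end{equation}

\section{Reduction to time-independent coefficients}\label{sec:red}

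In this section $\e$ and $\|U-U_0\|_r$ are small. The linear operators act on all functions, with no
symmetry imposed.

\subsection{Change of variables}\label{sec:change}

Let $\chi(t,\cdot)$ be the diffeomorphisms of $\Sp$ defined by
\[
\om\chi_t=b(t,\chi),\qquad \chi(\pi/2,x)=x .
\]
The field $b$ is odd with respect to both $t=0$ and $t=\pi$. By uniqueness $\chi$ is even with respect
to both, and so it is $2\pi$-periodic. The same argument applies to the particles inside the body. Put
\[
X=(Rx)\circ\chi,\qquad \tilde a=\frac{a\circ\chi}{\det d\chi},\qquad
\pp(U,\e)=(X-x,\ \tilde a-1,\ \om-\om_0).
\]
We transform $h$ and $L_1$ as densities, $h\mapsto(\det d\chi)\,h\circ\chi$, and $k$ and $L_2$ as
functions. Then \eqref{good} becomes
\begin{equation}\label{L}
\mL=T_1LT_2,\qquad L=\begin{pmatrix}\om\pa_t&-G\\ P&\om\pa_t\end{pmatrix},\qquad
G=G_X,\quad P=\tilde a-\mN_X .
\end{equation}
The operators $T_i^{\pm1}$ and their adjoints are made of multiplications and compositions with
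$\chi^{\pm1}$. Recall the classical bound
$\|f\circ\chi\|_s\le C_s(\|f\|_s+\|\chi\|_{C^s}\|f\|_1)$, $s\geq1$, for $\chi$ close to the identity,
and the fact that composition and inversion are smooth tame maps
(\cite{Hamilton}, \cite[Appendix B]{Baldi}). Differentiating the equation for $\chi$ and applying
Gronwall's lemma, one sees that $\chi$ is a smooth tame function of $b/\om$. Consequently $\pp(U,\e)$
is smooth tame, $\pp(U_0,0)=0$, and each operator $T$ among the $T_i^{\pm1}$ and their adjoints
satisfies
\begin{equation}\label{Ti}
\|Tf\|_s\le C_s\big(\|f\|_s+\|U\|_{s+r}\|f\|_0\big).
\end{equation}

\subsection{Descent: conjugation with pseudo-differential operators}

\begin{proposition}\label{prop:red}
There is a real-linear bijection $\Phi(\pp)$, from pairs of real functions to complex functions, such
that
\[
\Phi L\Phi^{-1}=\om(\pa_t+i\Lambda+\mR).
\]
Here $\Phi^{\pm1}$ are tame of order $1/2$, $\mR$ is tame of order $-8$, and $\Lambda\in\mO^{1/2}$ is
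self-adjoint and independent of $t$. The principal symbol of $\Lambda$ is
\begin{equation}\label{symb}
\mathfrak s(x,\xi)=\om^{-1}\big\la(\tilde a\,|dX\,\xi^\perp|)^{1/2}\big\ra,
\end{equation}
and $\Lambda_0=\Lambda(0)$ acts on $\mH_j$ as $\max\{2,\sqrt{\lm_j}/\om_0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a Riccati equation.} We look for $Z\in\mO^{-1/2}$, equal to its transpose $Z^T$, with
\[
\varrho(Z):=\om Z_t+ZGZ+P\in\mO^{-9}.
\]
Let $E=\nu^{-1/2}(G-G_0)\nu^{-1/2}$, so that $G=\nu^{1/2}(I+E)\nu^{1/2}-\frac12$, and put
\[
Z_0=i\,\nu^{-1/4}\tilde a^{1/4}(I+E)^{-1/2}\tilde a^{1/4}\nu^{-1/4}.
\]
By Lemma \ref{lem:calc}$(i)$, $Z_0GZ_0+\tilde a\in\mO^{-1}$, whence $\varrho(Z_0)\in\mO^{-1/2}$.
Suppose that $Z=Z^T$, $Z-Z_0\in\mO^{-1}$, and $\varrho=\varrho(Z)\in\mO^{-m}$ with $m\ge1/2$. The
correction
\[
\hat Z=\tfrac14\big(\varrho\,\tilde a^{-1}Z_0+Z_0\tilde a^{-1}\varrho\big)\in\mO^{-m-1/2}
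\]
is symmetric, and $\hat ZGZ+ZG\hat Z+\varrho\in\mO^{-m-1/2}$. The terms $\hat Z_t$ and $\hat ZG\hat Z$
lie in the same class. Thus $\varrho(Z+\hat Z)\in\mO^{-m-1/2}$, and finitely many steps give $Z$.

By equivariance, $Z(0)$ is independent of $t$ and scalar on each $\mH_j$, with leading part
$i\nu^{-1/2}$. After adding a fixed operator of finite rank we may assume $\Im Z(0)>0$. Put
\[
\Theta_0=(\Im Z(0))^{1/2},\qquad \Theta=\big(\Theta_0^{-1}(\Im Z)\Theta_0^{-1}\big)^{1/2}\Theta_0 .
\]
Then $\Theta$ is real, $\Theta^{\pm1}\in\mO^{\mp1/4}$, and $\Theta^T\Theta=\Im Z$.

\emph{Step 2: a scalar equation.} For real $h,k$ let $\zeta=\mZ(h,k)=\Theta^{-T}(k-Zh)$. The inverse
map is $h=-\Theta^{-1}\Im\zeta$, $k=\Theta^T\zeta+Zh$. If $L(h,k)=(f_1,f_2)$ and $y=k-Zh$, then
$f_2-Zf_1=\om y_t+ZGy+\varrho(Z)h$. Therefore
\[
\mZ L\mZ^{-1}\zeta=\om\zeta_t+M\zeta-\Theta^{-T}\varrho(Z)\Theta^{-1}\Im\zeta,\qquad
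M=\Theta^{-T}(\om\Theta_t^T+ZG\Theta^T).
\]
Since $\Im(ZGZ)=ZG\Im Z+(\Im Z)G\bar Z$, we have
$M+M^*=\Theta^{-T}(\Im\varrho(Z))\Theta^{-1}\in\mO^{-8}$. So, up to a tame remainder of order $-8$,
the operator is $i\om(D_t+A)$. Here $A=(M-M^*)/(2i\om)\in\mO^{1/2}$ is self-adjoint, with principal
symbol $\om^{-1}(\tilde a|dX\,\xi^\perp|)^{1/2}$.

\emph{Step 3: averaging in time.} Suppose that $A-\la A\ra\in\mO^m$, $m\le1/2$. Let $S\in\mO^m$ be its
primitive in $t$ with zero mean, and let $\ad=i[S,\cdot\,]$. Then $\ad D_t=\la A\ra-A$, and
\[
e^{iS}(D_t+A)e^{-iS}=\sum_{k<N}\frac{\ad^k(D_t+A)}{k!}
+\int_0^1\frac{(1-\theta)^{N-1}}{(N-1)!}\,e^{i\theta S}\ad^N(D_t+A)e^{-i\theta S}\,d\theta .
\]
On the classes $\mO$, the map $\ad$ preserves self-adjointness and lowers the order by
$1-m\ge1/2$. Hence the sum is $D_t+A'$, with $A'$ self-adjoint and $A'-\la A\ra\in\mO^{m-1/2}$. By
Lemma \ref{lem:calc}$(iii)$,$(iv)$, the integral is tame of order $-8$ for $N$ large, and so is the
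conjugate of the previous remainder. After finitely many steps the time-dependent part has order $-8$
and can be moved into $\mR$. We let $\Lambda$ be the final time mean, and $\Phi$ the product of the
exponentials and $\mZ$.

At $\pp=0$ all the $S$ vanish, and $M^2=-\lm_j+O(j^{-8})$ on $\mH_j$. So
$\Lambda(0)=\sqrt{\lm_j}/\om_0+O(j^{-8})$ on $\mH_j$. Moving a fixed operator of order $-8$ into $\mR$
gives the stated $\Lambda_0$.
\end{proof}

\subsection{Variation of the eigenvalues}

The family $\bar\Lambda(\e)=\Lambda(\pp(\bar U(\e),\e))$ is smooth in $\e$, with values in
$\Psi^{1/2}$. The term of order $\e$ in $\pp$ is a multiple of $\cos t$, while $\Lambda$ does not
change when $\pp$ is translated in time by $\pi$. Hence
\[
\bar\Lambda(\e)=\Lambda_0+\e^2\Lambda_2+O(\e^3),\qquad
\mathfrak s=\om_0^{-1}|\xi|^{1/2}\big(1+\e^2\mathfrak s_2(x,\xi/|\xi|)+O(\e^3)\big).
\]

\begin{proposition}[Transversality]\label{prop:trans}
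The mean of $\mathfrak s_2$ over any orbit of the geodesic flow of $\Sp$ is at least
$(1-3/\pi)\,n/8>0$.
\end{proposition}

\begin{proof} See Appendix \ref{app:C}. The proof uses no symmetry of $Y$. \end{proof}

Let $\mu_1(U,\e)\le\mu_2(U,\e)\le\dots$ be the eigenvalues of $\Lambda(\pp(U,\e))$ on $L^2(\Sp)$. They
are all at least $1$. For a function of $\e$, let $|\cdot|_s$ be the sum of its supremum and its
Lipschitz constant in the norm $\|\cdot\|_s$.

\begin{lemma}\label{lem:meas}
There is $l_0$ with the following property. Let $\rho>0$ be small, and let $U(\e)$ be defined on a
closed subset of $[\rho,2\rho]$, with $|U-\bar U|_r\le\rho^3$. For $N\ge1$, the set of $\e$ such that
\begin{equation}\label{bad}
|\mu_j(U(\e),\e)-l|<2l^{-8}
\end{equation}
for some $j$ and some integer $l\ge\max\{l_0,N\}$ has measure at most
$C\rho^{-1}\max\{N,\rho^{-1}\}^{-3}$.
\end{lemma}

\begin{proof}
The Hamiltonian flow of $|\xi|^{1/2}$ is a reparametrization of the geodesic flow, which is periodic.
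So the principal symbol of $\Lambda_2$ differs from its geodesic mean by the Poisson bracket of
$|\xi|^{1/2}$ with a real symbol of degree $1$. By Proposition \ref{prop:trans} there is then a
self-adjoint $J\in\Psi^1$ such that $\Lambda_2+i[J,\Lambda_0]$ has positive principal symbol.
G\aa rding's inequality gives $\Lambda_2+i[J,\Lambda_0]\ge c\nu^{1/2}-C$.

Write $\Lambda(\e)=\Lambda(\pp(U(\e),\e))$. For $r$ large, $\Lambda(\e)-\bar\Lambda(\e)$ and its
difference quotients are $O(\rho^3)$ in any given finite set of seminorms of $\Psi^{1/2}$. The unitary
group $e^{i\theta J}$ is locally bounded on $H^{1/4}(\Sp)$. Therefore
$\tilde\Lambda(\e)=e^{i\e^2J}\Lambda(\e)e^{-i\e^2J}$ satisfies, as a quadratic form on $H^{1/4}$,
\[
\tilde\Lambda(\e)-\tilde\Lambda(\e')\ge\rho(\e-\e')\big(c\tilde\Lambda(\e')-C\big),\qquad \e>\e',
\]
with new constants $c,C>0$. By the min-max principle,
$\mu_j(\e)-\mu_j(\e')\ge\rho(\e-\e')$ whenever $\mu_j(\e')\ge l_0-1$, if $l_0$ is large. For fixed
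$(l,j)$, the set \eqref{bad} thus has diameter at most $4\rho^{-1}l^{-8}$.

The min-max principle also gives $|\mu_j-\mu_j^0|\le C\rho^2\mu_j^0$, where $\mu_j^0$ are the
eigenvalues of $\Lambda_0$. So at most $Cl^4$ indices $j$ occur for each $l$. Finally,
$|\mu_j^0-l|\ge c/l$ for $l\ge3$ by Lemma \ref{lem:res}. Hence \eqref{bad} implies
$c/l\le C\rho^2l+2l^{-8}$, and so $l\ge c'/\rho$ if $l_0$ is large. It remains to sum
$C\rho^{-1}l^{-4}$ over these $l$.
\end{proof}

\section{Inversion of the linearized operator}\label{sec:inv}

Let $S_N$ be the spectral projection of $(1-\pa_t^2-\Delta)^{1/2}$ on $[0,N]$, extended as the
identity on the component $\om$. It preserves $\mX\times\R$, and for $\alpha\ge0$
\[
\|S_Nf\|_{s+\alpha}\le N^\alpha\|f\|_s,\qquad \|(I-S_N)f\|_s\le N^{-\alpha}\|f\|_{s+\alpha}.
\]

\begin{proposition}\label{prop:inv}
Let $\e>0$ be small, let $U\in\mX\times\R$ satisfy $\|U-\bar U(\e)\|_r\le\e^3$, and assume that
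\begin{equation}\label{dioph}
|\mu_j(U,\e)-l|\ge l^{-8}\qquad\text{for all }j\text{ and all integers }l\ge l_0 .
\end{equation}
Then $\mF'(U,\e)$ is a bijection of $\mX\times\R$, and for all integers $s\ge0$
\begin{equation}\label{inv}
\|\mF'(U,\e)^{-1}f\|_s\le C_s\e^{-2}\big(\|f\|_{s+r}+\|U\|_{s+r}\|f\|_r\big).
\end{equation}
The loss $r$ does not depend on the order $K$ of the approximate solution.
\end{proposition}

\begin{proof}
Call an operator $E$ \emph{regularizing} if
$\|Ef\|_{s+1}\le C_s(\|f\|_s+\|U\|_{s+r}\|f\|_0)$ for all $s$.

\emph{Step 1: a parametrix.} Let $\varphi_0(l,\mu)$ be the indicator function of $|l|+\mu<2l_0$, and
let $\varphi=(1-\varphi_0)/(i(l+\mu))$, with $\varphi=0$ where $\varphi_0=1$. If $\varphi_0=0$ and
$|l+\mu|<1$, then $l\le-l_0$ and $|l|\le2\mu$. So \eqref{dioph} gives
$(1+|l|)|\varphi|\le C\mu^9$ on $\Z\times\operatorname{spec}\Lambda$. By Lemma \ref{lem:calc}$(v)$,
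both $\mD=\varphi(D_t,\Lambda)$ and $\pa_t\mD$ satisfy the tame estimates of order $9/2$. For
$\mD_0=\varphi_0(D_t,\Lambda)$ and $\pa_t\mD_0$ the order can be taken as negative as we wish. Put
\[
Q=\om^{-1}T_2^{-1}\Phi^{-1}\mD\,\Phi\,T_1^{-1},\qquad\text{so that}\qquad
\mL Q-I=T_1\Phi^{-1}(\mR\mD-\mD_0)\Phi\,T_1^{-1}.
\]
In the product
$\Phi^{-1}\mR\mD\Phi=(\Phi^{-1}\mR\nu^6)(\nu^{-6}\mD\nu^{1/2})(\nu^{-1/2}\Phi)$
the outer factors have order $0$. The middle one still has order $0$ after applying $\nu$ or $\pa_t$.
The same holds for the term with $\mD_0$. By \eqref{Ti}, $\mL Q-I$ is regularizing. Moreover $Q$
satisfies \eqref{inv} without the factor $\e^{-2}$. Applying \eqref{Ti} to the adjoint of $T_2^{-1}$,
and \eqref{tame} with negative $\alpha$, we also get
\begin{equation}\label{weak}
|(Qf,h)|\le C\|f\|_0\|h\|_r .
\end{equation}

Let $\mathbb P$ be the orthogonal projection onto $\mX$. It is an average over symmetries of $\mL$, so
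it commutes with $\mL$ and has norm one in every $H^s$. For $(f,c)\in\mX\times\R$ put
$Q_1(f,c)=(\mathbb PQf,0)$. By \eqref{border} and \eqref{weak},
\[
(\mF'+\Pi_*)Q_1=I+E_1,\qquad E_1\text{ regularizing}.
\]

\emph{Step 2: low frequencies.} Let $T_0=(\mF_0'+\Pi_*)^{-1}$ and $Q_2=Q_1-T_0S_NE_1$. Then
\[
(\mF'+\Pi_*)Q_2=I+E_2,\qquad E_2=(I-S_N)E_1-(\mF'-\mF_0')T_0S_NE_1 .
\]
The range of $T_0S_N$ is a fixed finite-dimensional space of smooth functions. Hence $E_2$ is
regularizing, and its norm on $L^2$ is at most $C/N+C_N\e$. We fix $N$ and then take $\e$ small, so
that this is at most $1/2$. Then $I+E_2$ is invertible on $L^2$. If $h=(I+E_2)^{-1}f$, the identity
$h=f-E_2h$ and induction on $s$ show that $h$ is smooth and that
$\|h\|_s\le C_s(\|f\|_s+\|U\|_{s+r}\|f\|_0)$. Thus $T=Q_2(I+E_2)^{-1}$ is a right inverse of
$\mF'+\Pi_*$, and it satisfies \eqref{inv} without the factor $\e^{-2}$. A symmetric surjective
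operator is injective, so $T$ is the inverse. This concludes the proof if $n\ne5$.

\emph{Step 3: the case $n=5$.} By \eqref{zeps}, $(\mF'+\Pi_*)z=(1+2\kappa\e^2)U_*+O(\e^3)$. Applying
$T$ and pairing with $U_*$ gives $d:=1-(TU_*,U_*)=2\kappa\e^2+O(\e^3)$. Hence $d\ne0$, and
$(\mF')^{-1}f=Tf+d^{-1}(Tf,U_*)\,TU_*$ satisfies \eqref{inv}.
\end{proof}

\section{Nash--Moser iteration and Cantor set of amplitudes}\label{sec:NM}

We work on an interval $[\rho,2\rho]$ with $\rho$ small, using the Lipschitz norms $|\cdot|_s$, and we
omit $\e$ from the notation. Let $|U-\bar U|_{2r}\le\rho^3$ and $|z|_{2r}\le1$. Since $\mF$ is smooth
tame, for $r$ large
\begin{equation}\label{tameF}
\begin{gathered}
|\mF(U)|_s\le C_s(1+|U|_{s+r}),\qquad |\mF'(U)z|_r\le C|z|_{2r},\\
|\mF(U+z)-\mF(U)-\mF'(U)z|_r\le C|z|_{2r}^2 .
\end{gathered}
\end{equation}
On the set where \eqref{dioph} holds, we combine \eqref{inv} with the identity
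$A^{-1}-A'^{-1}=A^{-1}(A'-A)A'^{-1}$ for two values of $\e$. After increasing $r$, this gives
\begin{equation}\label{invLip}
|\mF'(U)^{-1}f|_s\le C_s\rho^{-4}\big(|f|_{s+r}+|U|_{s+r}|f|_r\big).
\end{equation}
We now fix the integer $r\ge4$, and then take $K=14r+1$ in Proposition \ref{prop:formal}. Let
$N_k=\rho^{-(3/2)^k}$, $U^0=\bar U$, $\mG_0=[\rho,2\rho]$, and define
\begin{gather*}
\mG_{k+1}=\big\{\e\in\mG_k:\ |\mu_j(U^k(\e),\e)-l|\ge(1+2^{-k})l^{-8}\ \text{ for all }j\text{ and }l\ge l_0\big\},\\
U^{k+1}=U^k+S_{N_k}z_k,\qquad z_k=-\mF'(U^k)^{-1}\mF(U^k)\qquad\text{on }\mG_{k+1}.
\end{gather*}

\begin{proposition}\label{prop:NM}
For small $\rho$ these definitions make sense for all $k$, and
\begin{equation}\label{ind}
|\mF(U^k)|_r\le N_k^{-14r},\qquad |U^{k+1}-U^k|_{2r}\le CN_k^{-11r},\qquad
|\mG_k\setminus\mG_{k+1}|\le C\rho^{-1}N_k^{-3}.
\end{equation}
On $\bigcap_k\mG_k$ the sequence converges in $C^\infty$ to a zero $U^\infty$ of $\mF$, with
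$\|U^\infty-\bar U\|_{2r}\le\rho^3$ and $\|U^\infty-\bar U\|_s\le C_s\rho$ for all $s$.
\end{proposition}

\subsection{Proof of convergence}

Put $e_k=|\mF(U^k)|_r$. By the choice of $K$, $e_0\le C\rho^K\le N_0^{-14r}$. Assume that the first
bound in \eqref{ind} holds up to the index $k$, and the second up to $k-1$. Then
$|U^k-\bar U|_{2r}\le\rho^3$, so $\mG_{k+1}$ is a well-defined closed set and $z_k$ exists on it.
Since $\rho^{-4}\le N_k^r$, \eqref{invLip} gives
\[
|S_{N_k}z_k|_{2r}\le N_k^{2r}|z_k|_0\le CN_k^{3r}e_k\le CN_k^{-11r}.
\]
For $s\ge2r$ let $b_k(s)=1+|U^k|_s$. By \eqref{tameF} and \eqref{invLip},
\[
|z_k|_{s-2r}\le C_sN_k^rb_k(s),\qquad b_{k+1}(s)\le C_sN_k^{3r}b_k(s).
\]
Now $\prod_{i<k}N_i\le N_k^2$, and $C_s^k/N_k$ is bounded uniformly in $k$ and $\rho\le1/2$. Hence
$b_k(s)\le C_s'N_k^{7r}$. Taking $s=34r$ and using \eqref{tameF} again,
\[
e_{k+1}\le C|(I-S_{N_k})z_k|_{2r}+C|S_{N_k}z_k|_{2r}^2
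\le CN_k^{-30r}N_k^{8r}+CN_k^{-22r}\le N_k^{-21r}=N_{k+1}^{-14r}
\]
for small $\rho$. This closes the induction. For every $s\ge r$, interpolation gives
\[
\|U^{k+1}-U^k\|_s\le C_s\big(N_k^{-11r}\,b_{k+1}(2s)+N_k^{-11r}\,b_k(2s)\big)^{1/2}\le C_sN_k^{-r/4}.
\]
The sum over $k$ is at most $C_s\rho$, and the statements about $U^\infty$ follow.

\subsection{Proof of the measure estimate}

For $k=0$, the last bound in \eqref{ind} is Lemma \ref{lem:meas}. Let $k\ge1$ and
$\e\in\mG_k\setminus\mG_{k+1}$. For some $j$ and some $l\ge l_0$,
\[
|\mu_j(U^k)-l|<(1+2^{-k})l^{-8},\qquad |\mu_j(U^{k-1})-l|\ge(1+2^{1-k})l^{-8}.
\]
By the min-max principle the two eigenvalues differ by at most
$Cl\|U^k-U^{k-1}\|_r\le ClN_k^{-7r}$. Therefore $l^9\ge c\,2^{-k}N_k^{7r}$, which forces $l\ge N_k$
when $\rho$ is small. Lemma \ref{lem:meas} with $N=N_k$ completes the proof of Proposition
\ref{prop:NM}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
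By \eqref{ind}, the part of $[\rho,2\rho]$ that is removed has measure at most
$C\rho^{-1}\sum_kN_k^{-3}\le C\rho^2$. Let $\mG$ be the union of the sets
$[\rho,2\rho)\cap\bigcap_k\mG_k$ over all small $\rho=2^{-i}$. It satisfies the required measure
bound. For $\e\in\mG$ write $U^\infty=(w,\om_\e)$ and take $u_\e=\e w$. The estimates follow from
Propositions \ref{prop:formal} and \ref{prop:NM} and Lemma \ref{lem:h}, and the symmetries from
$w\in\mX$.
\end{proof}

\appendix

\section{Kernel properties}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:res}]
We have $\lm_j=j-\frac32+\frac3{2(2j+1)}$, and $2(2n+1)(l^2\lm-j+\frac32)$ is an odd integer. Thus
\[
|\lm_j-l^2\lm|\ge\frac1{2(2n+1)}-\frac3{2(2j+1)},
\]
which has a positive lower bound for $j\ge3n+2$. Only finitely many $j$ remain, so it suffices to find
the exact resonances with $j\le3n+1$.

The sequence $\lm_j$ vanishes for $j=0,1$ and then increases strictly. So $l=1$ forces $j=n$. If
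$l\ge2$ we need $4\lm\le\lm_{3n+1}=2n(3n+1)/(2n+1)$, that is $n\le5$. For $n=5$ equality holds, and
$(l,j)=(2,16)$. For $n=3,4$ one has $9\lm>\lm_{3n+1}$, while $\lm_8<4\lm_3<\lm_9$ and
$\lm_{12}<4\lm_4<\lm_{13}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:five}]
Rescaling $w_0$ and $w_*$ multiplies $\kappa$ by a positive number. So we may take
\[
w_0=(\cos t,-\tfrac{\om_0}5\sin t)P_5,\qquad w_*=(\cos2t,-\tfrac{\om_0}8\sin2t)P_{16},\qquad
\om_0^2=\lm=\tfrac{40}{11}.
\]
By \eqref{H3}, \eqref{H4} and \eqref{block}, $\kappa$ is then a finite sum of rational numbers. We show
that the prime $827$ divides the denominator of exactly one of them.

Products and integrals of the Legendre polynomials involved, and the numbers $g_j^{\pm1}$, bring only
primes smaller than $70$ into the denominators. The remaining divisors are
\[
\lm_j-l^2\lm=\frac{2m_{l,j}}{11(2j+1)},\qquad m_{l,j}=11j(j-1)-20l^2(2j+1),
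\]
with $l=2$, $j\le10$, or with $l=1,3$ and $j=11,13,\dots,21$. Neither $m_{1,j}=(j-5)(11j+4)$ nor
$m_{2,j}=(j-16)(11j+5)$ is divisible by $827$ in these ranges. The six values of $-m_{3,j}$ are
\[
2930,\quad3144,\quad3270,\quad3308=4\cdot827,\quad3258,\quad3120 .
\]
So only the block $(3,17)$ matters. We have
$\Pi_{17}(\nabla P_5\cdot\nabla P_{16})=-2Z$, with $Z=\Pi_{17}(P_5P_{16})$. By \eqref{H3}, the mixed
term of $\nabla H_3$ in this block is $(f_1\cos3t,f_2\sin3t)Z$, where
\[
f_1=\frac{41}{11}-\frac12-\frac{g_5+g_{16}+g_{17}}4=\frac{997}{385},\qquad
f_2=\Big(\frac{53}{10}-\frac18\Big)\om_0=\frac{207}{40}\,\om_0 .
\]
Thus $17f_1-3\om_0f_2=-4786/385$, and $827$ does not divide $4786$. Finally
$\int Z^2=35(\int P_5P_{16}P_{17})^2$. By the classical formula for triple products of Legendre
polynomials, the last integral is a ratio of products of factorials of integers not exceeding $39$.
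Hence the second term of \eqref{block} for this block has $827$ in its reduced denominator, and no
other term does. It follows that $\kappa\ne0$.
\end{proof}

\section{Tame estimates}\label{app:B}

We use the standard calculus of pseudo-differential operators and layer potentials
\cite[Chapter 7]{Taylor}. We also use spectral invariance \cite{Beals}: an elliptic operator in
$\Psi^0$ which is invertible on $L^2$ has its inverse in $\Psi^0$. The invertible elements of the
Fr\'echet algebra $C^\infty(\T;\Psi^0)$ therefore form an open set, and inversion is continuous and
holomorphic on it.

\begin{proof}[Proof of Lemma \ref{lem:calc}]
$(i)$ Products and commutators are continuous bilinear maps between the spaces $\Psi^m$ concerned. The
power $(I+E)^\alpha$ is a Cauchy integral of resolvents over the circle $|z-1|=1/2$.

$(ii)$ For complex $X$ near the inclusion, let $d(x,y)$ be the principal square root of the bilinear
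expression $(X(x)-X(y))\cdot(X(x)-X(y))$. Let $\mathbf n$ be the outward vector area element of $X$,
and let $\mathcal K$ be the operator with kernel $d^{-3}\,\mathbf n(x)\cdot(X(x)-X(y))$. In a chart
write $y=x+\tau\vartheta$, $|\vartheta|=1$. The kernels of $\mN_X$ and $\mathcal K$ then have the form
$\tau^{-1}k(t,x,\tau,\vartheta)$, where $k$ is smooth up to $\tau=0$ and holomorphic in $X$. The
Fourier transform in $y-x$ maps such kernels linearly and continuously to classical symbols of order
$-1$. So $\mN_X,\mathcal K\in\mO^{-1}$. At $\pp=0$ we have $\mN_X=\frac32\nu^{-1}$, so
$\mN_X^{-1}\in\mO^1$ by $(i)$. The jump relation gives
$G_X=3(\frac12-\mathcal K)\mN_X^{-1}\in\mO^1$. Its principal symbol is $|\mathbf n|$ times the length
of $\xi$ in the induced metric, and this equals $|dX\,\xi^\perp|$.

$(iii)$ After multiplying by powers of $\nu$ we may assume $\alpha=m=0$. By continuity, $A(\pp)$ is
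uniformly bounded on $L^2$ in a complex ball $\|\pp\|_r\le2\delta$. Cauchy's estimates give, for
$\|\pp\|_r\le\delta$ and every $k$,
\[
\|d^kA(\pp)[q_1,\dots,q_k]f\|_0\le C_k\|q_1\|_r\cdots\|q_k\|_r\|f\|_0 .
\]
Let $\pa$ stand for any generator of $\T\times SO(3)$. These vector fields span the tangent spaces of
$\T\times\Sp$, and equivariance means that $[\pa,A(\pp)]=dA(\pp)[\pa\pp]$. Hence $\pa^s(A(\pp)f)$ is a
sum of terms
\begin{equation}\label{Leib}
d^kA(\pp)[\pa^{s_1}\pp,\dots,\pa^{s_k}\pp]\,\pa^{s_0}f,\qquad s_0+\dots+s_k=s,\quad s_1,\dots,s_k\ge1 .
\end{equation}
By interpolation,
$\|f\|_{s_0}\prod_i\|\pp\|_{r+s_i}\le C_s(\|f\|_s+\|\pp\|_{r+s}\|f\|_0)$, which proves \eqref{tame}.
The same argument applies to the derivatives of $A$ with respect to $\pp$.

$(iv)$ The function $f_\theta=\nu^\alpha e^{i\theta S}\nu^{-\alpha}f$ solves
$\pa_\theta f_\theta=iS'f_\theta$, with $S'=\nu^\alpha S\nu^{-\alpha}\in S+\mO^{-1/2}$. So
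$\|f_\theta\|_0\le C\|f\|_0$. The commutator $[\pa^s,S']f$ consists of the terms \eqref{Leib} with
$k\ge1$. Each is bounded by $C\|f\|_{s_0+1}\prod_i\|\pp\|_{r+s_i}$, and
$(s_0+1)+\sum_i(s_i-1)\le s$. If $\|\pp\|_{r+1}\le\delta$, interpolation gives
\[
\|[\pa^s,S']f\|_0\le C_s\big(\|f\|_s+\|\pp\|_{s+r+1}\|f\|_0\big).
\]
The energy estimate for $\pa^sf_\theta$ and Gronwall's lemma give the claim.

$(v)$ By $(i)$, $\Lambda^k\in\mO^{k/2}$ for all $k\in\Z$. Powers of $\Lambda$ commute with
$T=\varphi(D_t,\Lambda)$, so by $(iii)$ it suffices to treat $\alpha=m=0$. The case $s=0$ is the
spectral theorem. If \eqref{tame} holds for $s$, then
\begin{align*}
\|Tf\|_{s+1}&\le C\|T\pa_tf\|_s+C\|(\nu\Lambda^{-2})\,T\,(\Lambda^2\nu^{-1})\,\nu f\|_s\\
&\le C_s\big(\|f\|_{s+1}+\|\pp\|_{s+r}\|f\|_1\big)\le C_s\big(\|f\|_{s+1}+\|\pp\|_{s+1+r}\|f\|_0\big).
\qedhere
\end{align*}
\end{proof}

\section{Proofs of the two inequalities}\label{app:C}

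\begin{proof}[Proof of Lemma \ref{lem:h}]
Put $\s=j/(2n)$ and $\ell=2\lm-1\in(0,2n-1]$. We have
\begin{gather*}
4\lm-jg_{2n}=\frac{4n}{4n+1}\big(\ell+(2n-1)(1-\s)\big),\qquad
p+(4g-2)j=2\s\big(2\ell-2\lm(1-\s)\big),\\
p=4(n-1)\s^2+2g\s(1-\s),\qquad (4n+1)\ell=8n^2-14n+1+g .
\end{gather*}
Substituting $\s=0$ and $\s=1$ in \eqref{hj} gives $\hh_0$ and $\hh_{2n}$. For $n\le5$, the integer
parts of $\hh_2,\hh_4,\dots,\hh_{2n-2}$ are
\[
56,\ 20\quad(n=3);\qquad 127,\ 39,\ 57\quad(n=4);\qquad 232,\ 93,\ 58,\ 107\quad(n=5),
\]
and all of them exceed $n(2n-2)$.

Let $n\ge6$. Since $\lm_j\le jg_{2n}$, the identities above give
$4\lm-\lm_j\ge4n\ell(2-\s)/(4n+1)$ and $0\le p+(4g-2)j\le2\ell\s(1+\s)$. So the last fraction in
\eqref{hj} is at most
\[
2(4n+1)\ell\,\frac{\s^3(1+\s)^2}{2-\s}\le(16n^2-28n+4)(\s^3-\s^4+4\s^5).
\]
Here we used $(2-\s)(1-\s+4\s^2)-(1+\s)^2=(1-\s)(1-2\s)^2$. Next, let $p_0=4(n-1)\s^2$. For $n\ge6$
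one has $8j+20+4p_0\ge(2n+1)\s(8+7\s)$, and hence
\[
(8j+20)p+2p^2\ge(8j+20)p_0+2p_0^2+4(n-1)\s^2(1-\s)(8+7\s).
\]
In the other terms of \eqref{hj} we use $g\le1$ and $\lm\le n-1$, and we drop $3\delta_j^2/(j-1)$.
Collecting powers of $n$, we get
\[
\hh_j\ge8(n-3)\s^5+8(1-\s)\big(2n^2q_2-nq_1+q_0\big),
\]
where, on $[0,1]$,
\begin{gather*}
q_2=1-\s-2\s^2+\s^3+4\s^4,\qquad q_1=\s(1-\s)(7-2\s^2)+11\s^4\ge0,\\
q_0=(1-\s)(3+8\s-\s^2-10\s^3)-11\s^4\ge-2n\s^4 .
\end{gather*}
Since $n\ge6$, with $z=\s-\frac12$,
\[
\frac8{n^2}(2n^2q_2-nq_1+q_0)-2\ \ge\ 16q_2-\frac43(q_1+2\s^4)-2
=\frac23\Big(\frac98-18z+107z^2+160z^3+66z^4\Big).
\]
This is positive for $-\frac12\le z\le0$ because $107+160z>0$. It is positive for $z\ge0$ because
$18^2<4\cdot\frac98\cdot107$. Therefore $\hh_j\ge2n^2(1-\s)=n(2n-j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
Fix a great circle. Let a prime denote the derivative along it, $[\,\cdot\,]$ the mean over it, and
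$Y_\perp$ the derivative of $Y$ in the normal direction.

\emph{Step 1: the coefficient $a$.} Since $b=-\e\om_0\sin t\,\nabla Y/n+O(\e^2)$, the map
$\chi(t,\cdot)$ is, up to $O(\e^3)$, the time-one flow of a vector field
$\e\cos t\,\nabla Y/n+\e^2\beta_2(t,\cdot)$. Let $\mathsf a=(aR)\circ\chi$. Formula \eqref{aR} holds
for $\bar U(\e)$ up to $O(\e^3)$, and by \eqref{gam}
\[
\gamma R=1-(1+\tfrac12\bg)\eta+(\gamma_2+\gamma_1\eta-\eta^2)+\dots
\]
Since $1+g/2+\lm=n$, we obtain $\mathsf a=1-\e nY\cos t+\e^2\mathsf a_2+O(\e^3)$. The term
$(D^2\log R)\circ\chi$ is a time derivative, so it has zero time mean. By Proposition
\ref{prop:formal} and \eqref{f012}, the time mean of the second order part of $\eta$ is
$\sum_j\frac{p+u}{8g_j}\Pi_jY^2$. Hence
\begin{align*}
\la\mathsf a_2\ra&=\sum_j\Big(-\frac{3j(p+u)}{16(j-1)}+\frac{11}8+\frac{g_j}{16}+\frac{5g}8
+\frac{3(j-2n)}8\Big)\Pi_jY^2
-\frac{2+g}{4n}|\nabla Y|^2+\frac\lm2Y^2-\frac g{2n}|\nabla Y|^2 .
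\end{align*}
The last three terms come from the composition with $\chi$, from $(D\log R)^2$, and from $|b|^2$. This
simplifies to
\begin{equation}\label{a2}
\la\mathsf a_2\ra=\Big(1-\frac{3n}2+2\beta n(n+1)\Big)Y^2-2\beta|\nabla Y|^2+\sum_jt_j\Pi_jY^2,\qquad
\beta=\frac{2+3g}{8n},\quad t_j=\frac{3j\delta_j}{16(j-1)}.
\end{equation}
Note that $t_0=t_{2n}=0$. Since $|gj-2|\le j-1$ for $j\ge2$, we also have
\begin{equation}\label{tj}
|t_j|\le\frac{3j(2n-j)}{16n}.
\end{equation}

\emph{Step 2: the symbol.} The function $(\tilde a|dX\,\xi^\perp|)^{1/2}$ in \eqref{symb} is the
pull-back, by the cotangent lift of $\chi$, of
\[
(aR)^{1/2}\big(|\xi|^2+R^{-2}(\xi^\perp\cdot\nabla R)^2\big)^{1/4}.
\]
At order $\e^2$, the field $\beta_2$ contributes a Poisson bracket with $|\xi|^{1/2}$, whose geodesic
mean is zero. Along the lifted flow of $\nabla Y$, the covariant derivative of $\xi$ is
$-(\nabla^2Y)\xi$. With $e=\xi/|\xi|$, the first two derivatives of $\log|\xi|$ along this flow are
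therefore $-Y''$ and
\[
-(\nabla_{\nabla Y}\nabla^2Y)(e,e)+2Y_\perp'^2=Y''^2+3Y_\perp'^2+Y_\perp^2-\tfrac12(|\nabla Y|^2)'',
\]
by the Ricci identity on the unit sphere. Thus, up to $O(\e^3)$ and to terms of order $\e^2$ with zero
geodesic mean, the pull-back equals
\[
|\xi|^{1/2}\mathsf a^{1/2}\exp\Big\{-\frac{\e\cos t}{2n}Y''
+\frac{\e^2\cos^2t}{4n^2}\big(Y''^2+3Y_\perp'^2+(n^2+1)Y_\perp^2\big)\Big\}.
\]
Taking means, we find
\[
[\mathfrak s_2]=-\frac{\om_2}{\om_0}+\Big[\frac{\la\mathsf a_2\ra}2-\frac{n^2}{16}Y^2-\frac18Y'^2
+\frac{3Y''^2}{16n^2}+\frac{3Y_\perp'^2+(n^2+1)Y_\perp^2}{8n^2}\Big].
\]
Let $a_m$ and $b_m$, $|m|\le n$, be the Fourier coefficients of $Y$ and $Y_\perp$ on the circle. By
\eqref{om2}, \eqref{a2} and the value of $\hh_0$,
\begin{equation}\label{split}
[\mathfrak s_2]=\frac{n(2n+3)}8+\Sigma_1+\Sigma_2,
\end{equation}
where, with $d=n^2-m^2$,
\begin{gather*}
\Sigma_1=\sum_{j\ge2}\Big(\frac{\hh_j}{64g}\|\Pi_jY^2\|_0^2+\frac{t_j}2[\Pi_jY^2]\Big),\qquad
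\Sigma_2=\sum_m\Big\{\Big(\frac{3m^2+n^2+1}{8n^2}-\beta\Big)|b_m|^2-\alpha_m|a_m|^2\Big\},\\
\alpha_m=\frac{d(4n^2-3d)}{16n^2}+\frac{3n}4-\frac12-\beta(d+n).
\end{gather*}

\emph{Step 3: the sum $\Sigma_1$.} Let $A_k=4^{-k}\binom{2k}k=|P_{2k}(0)|$. The sequence
$(4k+1)A_k^2$ increases to $4/\pi$. For $f\in\mH_j$ the mean $[f]$ is $P_j(0)$ times the value of $f$
at a pole of the circle, so $[f]^2\le\frac4\pi\|f\|_0^2$. Completing the square, and using Lemma
\ref{lem:h} and \eqref{tj}, we obtain
\begin{equation}\label{S1}
\Sigma_1\ge-\sum_{j=2,4,\dots,2n-2}\frac{16\,g\,t_j^2}{\pi\hh_j}
\ge-\frac9{2\pi n^3}\sum_{k=1}^{n-1}k^2(n-k)\ge-\frac{3n}{8\pi}.
\end{equation}

\emph{Step 4: the sum $\Sigma_2$.} Expand $Y=\sum y_mY_m$ in the standard orthonormal basis whose
equator is the given circle, so that $\sum|y_m|^2=1$. If $n-m$ is odd, then $a_m=0$. If $m=n-2k$, then
$b_m=0$ and
\[
|a_m|^2=(2n+1)A_kA_{n-k}|y_m|^2,
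\]
by the addition theorem and the expansion $P_n(\cos\varphi)=\sum_kA_kA_{n-k}e^{i(n-2k)\varphi}$. We
claim that the $m$-th term of $\Sigma_2$ is at least $-\frac14n(n+1)|y_m|^2$.

Let $n-m$ be odd. The coefficient of $|b_m|^2$ is nonnegative if $n\ge4$, because then
$\beta\le1/8$. It is also positive for $n=3$, $m=\pm2$. For $n=3$, $m=0$ it equals $-1/63$, and
$|b_0|^2=\frac{63}4|y_0|^2$. The claim holds in all these cases.

Let $m=\pm n$. Then $(2n+1)\alpha_m=\frac32n(n-1)$, and we need $6(n-1)A_n/(n+1)\le1$. The ratio of
two consecutive terms of this sequence is $(2n^2+n)/(2n^2+2n-4)$. So its maximum is attained at $n=4$
and $n=5$, where it equals $63/64$.

Let $m=n-2k$ with $1\le k\le n-1$. If $n=3$, then $(2n+1)A_kA_{n-k}\alpha_m=15/16<3$. If $n\ge4$, then
\[
d=4k(n-k),\qquad d+n\ge4n,\qquad \beta\ge\frac1{2n},\qquad A_kA_{n-k}\le\frac2{\pi\sqrt{d+n}}.
\]
Since $\tau(4-3\tau^2)\le16/9$ on $[0,1]$,
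\[
\frac{\alpha_m}{\sqrt{d+n}}\le\frac n9+\frac{3n-10}{8\sqrt n}
\le\Big(\frac19+\frac1{4\sqrt{10}}\Big)n<\frac{\pi n}{16}.
\]
Hence $(2n+1)A_kA_{n-k}\alpha_m\le n(2n+1)/8$, and the claim is proved.

Thus $\Sigma_2\ge-n(n+1)/4$. Together with \eqref{split} and \eqref{S1}, this gives
$[\mathfrak s_2]\ge\frac n8-\frac{3n}{8\pi}$.
\end{proof}

\end{document}
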